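\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs,hyperref}
\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{theo}[subsection]{Theorem}
\newtheorem{lemm}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{coro}[subsection]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[subsection]{Remark}
\def\C{\mathbf C}\def\Z{\mathbf Z}\def\Q{\mathbf Q}\def\F{\mathbf F}
\def\Gm{\mathbf G_{\mathrm m}}
\def\M{\mathscr M}\def\N{\mathscr N}\def\OO{\mathscr O}
\def\abs#1{\left|#1\right|}
\def\trdeg{\operatorname{trdeg}}\def\Card{\operatorname{Card}}
\def\End{\operatorname{End}}\def\Gal{\operatorname{Gal}}
\let\phi\varphi \let\eps\varepsilon

\title[A non-archimedean Lindemann--Weierstrass theorem]
{A non-archimedean Lindemann--Weierstrass theorem for elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

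\begin{document}
\maketitle

\section{Introduction}

\subsection{}
The Lindemann--Weierstrass theorem turns the linear independence of algebraic numbers into the algebraic independence of their exponentials. The same is expected of the exponential map of any elliptic curve defined over a number field. Philippon~\cite{Ph83} and W\"ustholz~\cite{Wu83} proved it for curves with complex multiplication.

\begin{theo}[Elliptic Lindemann--Weierstrass, CM case]
Let $\wp$ be a complex Weierstrass function with algebraic invariants and with complex multiplication by a quadratic field~$k$. If $\alpha_1,\dots,\alpha_n$ are algebraic numbers, linearly independent over~$k$, then $\wp(\alpha_1),\dots,\wp(\alpha_n)$ are algebraically independent.
\end{theo}

Without complex multiplication, the method only shows that at least half of these values are algebraically independent (see~\cite{Wa08}), and the case $n=2$ is open.

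\subsection{}
These proofs apply the Schwarz lemma on large disks, on which $p$-adic exponential maps do not converge. Functional statements have fared better. Chambert-Loir and Loeser~\cite{CLL} proved an Ax--Lindemann theorem for the uniformization of Mumford curves of genus at least~$2$, and the case of Tate curves follows from Ax's work (see~\cite{EV}).

The introduction of~\cite{CLL} singles out the $p$-adic Lindemann--Weierstrass theorem as an open problem. For the ordinary exponential function, Nesterenko~\cite{Ne} had obtained half of the expected transcendence degree when $\alpha_1,\dots,\alpha_n$ form a basis of a number field, and a proof of the $p$-adic Schanuel conjecture was announced by OpenAI in December 2026. We know that announcement only through its description in~\cite{Bl}, and make no use of it. The conjecture does not cover elliptic functions. For those, Bertrand~\cite{Be} proved the transcendence of a single value, and we know of no earlier case of the $p$-adic Lindemann--Weierstrass statement with $n\geq2$.

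\subsection{}
In this paper we prove that statement for all elliptic curves over~$\Q$, \emph{with or without complex multiplication}, and for all $n$-tuples of numbers in the cyclotomic $\Z_p$-extension of~$\Q$, provided that $p>400^n$ (theorem~\ref{mt} and corollary~\ref{coro.lw}). In the same range, we obtain the elliptic analogue of the conjecture of Gelfond and Schneider on $\log\alpha,\alpha^\beta,\dots,\alpha^{\beta^n}$ (corollary~\ref{coro.gs}). We also obtain an arithmetic counterpart, in genus one, of the non-archimedean Ax--Lindemann theorem: Tate's uniformization maps multiplicatively independent units of this field to algebraically independent points (corollary~\ref{coro.units}).

The transcendence method itself provides only a sixth of the expected transcendence degree, and the rest comes from wild ramification. As in Ax's paper~\cite{Ax71}, an algebraic relation gives a linear relation between invariant differentials. The local Galois group, cyclic of order $d=p^r$, turns it into $d$~relations. Our main point is that more than $5d/6$ of them are linearly independent, whatever the initial relation. Less than a sixth of the transcendence degree is then left, a contradiction.

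To prove this, we treat $\pi^{-1}(\gamma-1)$ as a derivation, where $\pi$ is a uniformizer and $\gamma$ generates the Galois group. Modulo~$\pi$, the successive differences of the relation are governed by a recurrence of hypergeometric type over~$\F_p$, and the solutions of such a recurrence seldom vanish.

Galois symmetry has long been used to improve partial results of linear independence in the work on Leopoldt's conjecture~\cite{Ax65,EKW}. The analogy between wild automorphisms and derivations goes back to Sen~\cite{Sen}. Our lattices imitate those of G\'erard and Levelt~\cite{GL}, and counting zeros through short gaps is a familiar device for congruences involving factorials~\cite{GLS}.

We do not prove the elliptic Lindemann--Weierstrass conjecture for arbitrary algebraic numbers. The method needs a large local Galois group, and says nothing about tuples of elements of~$\Q_p$.

\section{Statement of the theorem}

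\subsection{The cyclotomic tower}
Throughout, $p$ is an odd prime, $\abs p=1/p$, and number fields are subfields of~$\C_p$. For $r\geq0$, let $K_r$ be the subfield of degree~$p^r$ of $\Q(\mu_{p^{r+1}})$ and let $L_r=\Q_pK_r$. The field $K_r$ is totally real. The extension $L_r/\Q_p$ is cyclic and totally ramified, and $\Gal(L_r/\Q_p)=\Gal(K_r/\Q)$. We set $K_\infty=\bigcup K_r$ and $L_\infty=\bigcup L_r$.

\subsection{Elliptic exponentials}\label{ss.exp}
Let $E$ be an elliptic curve with equation
\[ y^2+a_1xy+a_3y=x^3+a_2x^2+a_4x+a_6,\qquad a=(a_i)\in\OO_{\C_p}^5, \]
and invariant differential $\omega=dx/(2y+a_1x+a_3)$. We put $k_E=\Q(a)$. Near the origin, we write points in the form $(t:1:s)$, so that $t=x/y$.

The points with $\abs t,\abs s<1$ form a subgroup, parameterized by~$t$. The function~$s$, the group law and the inverse are given by power series with coefficients in~$\Z[a]$, and the logarithm has the form $\sum b_mt^m/m$ with $b_m\in\Z[a]$; see \cite[IV]{Si1}. The logarithm is an isomorphism from the subgroup $\abs t\leq1/p$ onto the disk $\abs z\leq1/p$. We denote its inverse by $\exp_E$, and we set
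\[ \wp_E(z)=x(\exp_E(z))\qquad(0<\abs z\leq1/p). \]

Elliptic curves over~$\Q_p$ will always be given by an equation with $a\in\Z_p^5$. Then $t(\exp_E(pz))\in\Z_p[[z]]$, and $\exp_E$ commutes with $\Gal(\overline{\Q}_p/\Q_p)$.

\subsection{Tate's uniformization}
Let $q\in p\Z_p$ be nonzero and let $E_q$ be the corresponding Tate curve \cite[V]{Si2}. Its uniformization
\[ u_q=(X_q,Y_q)\colon\C_p^\times\to E_q(\C_p) \]
is a Galois equivariant homomorphism with kernel~$q^\Z$, whose first coordinate is
\[ X_q(z)=\sum_{m\in\Z}\frac{q^mz}{(1-q^mz)^2}-2\sum_{m\geq1}\frac{mq^m}{1-q^m}. \]

\begin{theo}[Non-archimedean elliptic Lindemann--Weierstrass theorem]\label{mt}
Let $n\geq1$ and let $p>400^n$ be a prime number. Let $E$ be an elliptic curve over~$\Q_p$, and let $k$ be a field such that $k_E\subset k\subset\Q_p$ and $\trdeg_\Q k\leq7$.
\begin{enumerate}
\item Let $\alpha_1,\dots,\alpha_n\in K_\infty$ be such that $1,\alpha_1,\dots,\alpha_n$ are linearly independent over~$\Q$. Let $\lambda\in\Q_p^\times$ be such that $\abs{\lambda\alpha_i}\leq1/p$ for all~$i$. Then $\wp_E(\lambda\alpha_1),\dots,\wp_E(\lambda\alpha_n)$ are algebraically independent over~$k$.
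\item Assume that $E=E_q$. Let $\xi\in L_\infty^\times$ be algebraic over~$\Q$, and let $\xi_1,\dots,\xi_n$ belong to the multiplicative group generated by the conjugates of~$\xi$ over~$\Q_p$. If they are multiplicatively independent modulo~$\Q_p^\times$, then $X_q(\xi_1),\dots,X_q(\xi_n)$ are algebraically independent over~$k$.
\end{enumerate}
\end{theo}

Neither $E$, nor $\lambda$, nor $q$ is assumed to be algebraic. The bound~$7$ allows $k$ to contain the coefficients of~$E$, the number~$\lambda$ and a value $\wp_E(p^m\lambda)$.

Section~\ref{sec.examples} gives three special cases. In section~\ref{sec.philippon} we recall two theorems of Philippon, from which we deduce linear lower bounds for transcendence degrees in section~\ref{sec.lower}. Section~\ref{sec.wild} contains the estimate on wildly ramified extensions; it is elementary and can be read on its own. We apply it to points of~$E$ in section~\ref{sec.modules}, and prove the theorem in section~\ref{sec.proof}. The last section treats special tuples for arbitrary odd primes.

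\section{The examples of algebraic numbers and of units}\label{sec.examples}

\subsection{}
In this section, we assume that $p>400^n$. We shall use Bertrand's theorem \cite{Be} (see also~\cite{FP}): if $E$ is defined over~$\Q$ and $0<\abs z\leq1/p$, then $z$ and $\wp_E(z)$ are not both algebraic. We also note that the algebraic closure of $k_E(P_1,\dots,P_n)$, for points $P_i\in E(\C_p)$, depends only on their span in $E(\C_p)\otimes\Q$.

\begin{coro}\label{coro.lw}
Let $E$ be an elliptic curve over~$\Q$. Let $\alpha_1,\dots,\alpha_n\in K_\infty$ be linearly independent over~$\Q$, with $\abs{\alpha_i}\leq1/p$. Then $\wp_E(\alpha_1),\dots,\wp_E(\alpha_n)$ are algebraically independent over~$\Q$.
\end{coro}
\begin{proof}
If the span of the~$\alpha_i$ does not contain~$\Q$, this is theorem~\ref{mt} with $\lambda=1$ and $k=\Q$. Otherwise, we change the basis so that $\alpha_1=p$. The field $k=\Q(\wp_E(p))$ has transcendence degree~$1$ by Bertrand's theorem, and we apply theorem~\ref{mt} to $\alpha_2,\dots,\alpha_n$.
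\end{proof}

\begin{coro}\label{coro.gs}
Let $E$ be an elliptic curve over~$\Q$ and let $\lambda\in p\Z_p$ be a nonzero number such that $\exp_E(\lambda)$ is an algebraic point. For every algebraic integer $\beta\in K_\infty\setminus\Q$, the numbers
\[ \lambda,\ \wp_E(\beta\lambda),\ \wp_E(\beta^2\lambda),\ \dots,\ \wp_E(\beta^n\lambda) \]
are algebraically independent over~$\Q$.
\end{coro}
\begin{proof}
The degree of~$\beta$ is at least $p>n$, and $\lambda$ is transcendental by Bertrand's theorem. Apply theorem~\ref{mt} with $k=\Q(\lambda)$.
\end{proof}

\begin{coro}\label{coro.units}
Let $q\in p\Z_p$ be nonzero, and let $\xi_1,\dots,\xi_n$ be multiplicatively independent units of the ring of integers of~$K_\infty$. Then $X_q(\xi_1),\dots,X_q(\xi_n)$ are algebraically independent over $k_{E_q}(q)$.
\end{coro}
\begin{proof}
Choose $r$ such that $K_r$ contains the~$\xi_i$. By Minkowski's theorem, the conjugates of some unit~$\xi$ generate a subgroup of finite index in $\OO_{K_r}^\times$. We replace the~$\xi_i$ by powers which lie in this subgroup. Since $K_r\cap\Q_p=\Q$, they are independent modulo~$\Q_p^\times$, and the second part of theorem~\ref{mt} applies.
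\end{proof}

\section{Algebraic independence --- Philippon's theorems}\label{sec.philippon}

The first result is Philippon's criterion \cite[th\'eor\`eme~2.11]{Ph86a} at a finite place, in the case where all the functions occurring in it are multiples of powers of~$N$.

\begin{theo}\label{theo.criterion}
Let $K\subset\C_p$ be a number field and let $\theta\in\C_p^m$. Let $\delta,\sigma,\mu,\nu,c$ be positive real numbers such that $\delta\leq\sigma<\mu$ and $\nu<\mu$. Assume that, for every large integer~$N$, there is a finite family of polynomials $Q\in\OO_K[X_1,\dots,X_m]$ such that:
\begin{enumerate}
\item their degrees are $O(N^\delta)$, and the complex absolute values of their coefficients are at most $\exp(O(N^\sigma))$;
\item each of them satisfies $\abs{Q(\theta)}\leq\exp(-cN^\mu)$;
\item they have no common zero in~$\C_p^m$ at distance at most $\exp(-N^\nu)$ from~$\theta$.
\end{enumerate}
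Then $\trdeg_\Q\Q(\theta)\geq(\mu-\sigma)/\delta$.
\end{theo}

The second one is his zero estimate \cite[th\'eor\`eme~2.1]{Ph86b}. We view $\Gm$ in~$\mathbf P_1$ and $E$ in~$\mathbf P_2$, and we measure degrees in~$E^d$ by $\OO(1,\dots,1)$. The constant~$c_0$ below does not depend on~$E$, because all Weierstrass cubics have a complete system of addition laws of bidegree $(2,2)$; see~\cite{BoL}.

\begin{theo}\label{theo.zero}
Let $E$ be an elliptic curve over~$\C_p$, let $\mathbf G=\Gm^e\times E^d$, and let $\Sigma\subset\mathbf G(\C_p)$ be a finite set containing the origin. Assume that a multihomogeneous polynomial, of degree $M\geq1$ on each factor~$\Gm$ and of degree $N\geq1$ on each factor~$E$, vanishes at all sums of $e+d$ elements of~$\Sigma$, but not identically on~$\mathbf G$. Then there is a connected subgroup $\mathbf G'=T\times B\neq\mathbf G$, where $T\subset\Gm^e$ and $B\subset E^d$ have codimensions $\tau$ and~$\beta$, such that
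\[ \Card\big((\Sigma+\mathbf G')/\mathbf G'\big)\cdot\deg B\leq c_0M^\tau N^\beta. \]
Here $c_0\geq1$ depends only on $e$ and~$d$.
\end{theo}

\begin{lemm}\label{lemm.norm}
Every abelian subvariety $B\subset E^d$ of codimension~$\beta$ is killed by a matrix $\chi\in\mathrm M_d(\End E)$ of rank~$\beta$ whose entries have complex absolute values at most $\deg B$.
\end{lemm}
\begin{proof}
We may work over~$\C$. Let $f$ be the exponent of the polarization induced on~$B$ by the principal product polarization of~$E^d$; one has $f\leq\deg B$. The norm endomorphism~$N_B$ of \cite[\S5.3]{BL} acts on the Lie algebra of~$E^d$ as $f$ times the orthogonal projection onto that of~$B$. Take $\chi=f-N_B$.
\end{proof}

\section{Linear lower bounds}\label{sec.lower}

The two propositions of this section follow the classical method of \cite{MW,Ph86a,Wa86}. We prove them in the form that we need, without seeking the best constants. Implied constants do not depend on the parameter~$N$.

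\subsection{}\label{ss.perturb}
Let $E$ be an elliptic curve over~$\Q_p$ and let $P=(P_1,\dots,P_d)$, where $P_j=(t_j:1:s_j)\in E(\C_p)$ and $\abs{t_j},\abs{s_j}\leq1/p$. We shall apply theorem~\ref{theo.criterion} to the point
\[ \theta=(a,t_1,s_1,\dots,t_d,s_d). \]
Our families of polynomials will always contain the $d$ equations which express that $P_j\in E$. If $\eta$ is small, a zero~$\theta'$ of these equations at distance at most~$\eta$ from~$\theta$ defines an elliptic curve~$E'$ and a point $P'\in E'(\C_p)^d$. By the integrality properties recalled in~\S\ref{ss.exp}, we have, for all $h\in\Z^d$ and all~$j$,
\begin{equation}\label{eq.lipschitz}
\Big|t\Big(\sum h_iP'_i\Big)-t\Big(\sum h_iP_i\Big)\Big|\leq\eta,\qquad
\abs{\log_{E'}P'_j-\log_EP_j}\leq\eta.
\end{equation}

\subsection{}\label{ss.addition}
Let $H\geq2$ and let $h\in\Z^d$ have entries $O(H)$. There is a finite set~$\mathscr A_h$ of triples of integer polynomials in the coordinates of~$\theta$, of degrees and logarithmic heights $O(H^2)$, with the following property. At every~$\theta'$ as above, each triple either vanishes or gives projective coordinates of $\sum h_jP'_j$, and at least one triple does not vanish.

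Indeed, write this point as a sum of $2^l=O(H)$ points among $0$ and the~$\pm P'_j$, and add them in pairs by the addition laws of~\cite{BoL}, whose coefficients lie in~$\Z[a]$. Each of the $l$ stages multiplies degrees and logarithmic lengths by at most~$4$, up to an additive constant.

Let $R(T_1,\dots,T_d)$ be a polynomial of partial degrees at most~$N$, and let
\[ \widetilde R=\prod_iY_i^N\cdot R(X_1/Y_1,\dots,X_d/Y_d), \]
where $(X_i:Y_i:Z_i)$ are the coordinates on the $i$th factor of~$E^d$. If $R\neq0$, then $\widetilde R$ does not vanish identically on~$E'^d$.

Let $A\in\mathrm M_d(\Z)$ have entries $O(H)$ and rows $h_1,\dots,h_d$. We denote by $\mathscr Q(R,A)$ the family obtained by substituting triples from $\mathscr A_{h_1},\dots,\mathscr A_{h_d}$ into~$\widetilde R$, in all possible ways. Its members have degrees $O(NH^2)$, and their logarithmic heights exceed that of~$R$ by $O(NH^2)$. Since $\theta$ has integral coordinates, they satisfy
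\[ \abs{Q(\theta)}\leq\abs{R(t(AP))}. \]
If they all vanish at~$\theta'$, then $\widetilde R$ vanishes at~$AP'$.

\begin{prop}\label{prop.exp}
Let $E$ be an elliptic curve over~$\Q_p$, let $K$ be a totally real number field with integral basis $(w_1,\dots,w_d)$, and let $\lambda\in p^2\Z_p$ be nonzero. Then
\[ \trdeg_\Q k_E\big(\exp_E(\lambda w_1),\dots,\exp_E(\lambda w_d)\big)\geq\frac{d-3}6. \]
\end{prop}
\begin{proof}
We may assume that $d>3$. Put $P_j=\exp_E(\lambda w_j)$. Let $N$ be large and let $S=\lfloor(N^{d+3}/d)^{1/2}\rfloor$.

For $R\in\Z[T_1,\dots,T_d]$, the power series
\[ f_R(z)=R\big(t(\exp_E(pw_1z)),\dots,t(\exp_E(pw_dz))\big) \]
has its coefficients in the ring of integers of~$\Q_pK$. Modulo~$p^S$, there are at most $p^{dS^2}$ possibilities for its first $S$ coefficients. There are more than $p^{N^{d+3}}\geq p^{dS^2}$ polynomials of partial degrees at most~$N$ with coefficients in $[0,p^{N^3})$. Taking a difference, we find $R\neq0$, with such degrees and with logarithmic height $O(N^3)$, such that $\abs{f_R(z)}\leq p^{-S}$ whenever $\abs z\leq1/p$.

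For $\kappa=\sum m_iw_i\in\OO_K$, define $A_\kappa\in\mathrm M_d(\Z)$ by $\kappa w_i=\sum_j(A_\kappa)_{ij}w_j$. Then $R(t(A_\kappa P))=f_R(\lambda\kappa/p)$. Fix an integer $c_1\geq c_0$, and consider the union of the families $\mathscr Q(R,A_\kappa)$ for $0\leq m_i\leq dc_1N$. It satisfies the first two conditions of theorem~\ref{theo.criterion}, with $\delta=\sigma=3$ and $\mu=(d+3)/2$. It remains to check the third one, with $\nu=1$.

Let $\theta'$ be a common zero at distance at most $\exp(-N)$ from~$\theta$. We apply theorem~\ref{theo.zero} to~$E'^d$ and to the set~$\Sigma$ of points $A_\kappa P'$ with $0\leq m_i\leq c_1N$. This gives an abelian subvariety $B\neq E'^d$ such that $\deg B\leq c_0N^d$ and such that $\Sigma$ meets at most $c_0N^d$ cosets of~$B$. Two distinct values of~$\kappa$ thus give the same coset. Hence $A_\kappa P'\in B$ for some $\kappa\neq0$ with $\abs{m_i}\leq c_1N$.

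Let $(\chi_1,\dots,\chi_d)$ be a nonzero row of the matrix given by lemma~\ref{lemm.norm}, and identify $\End E'$ with a subring of~$\C_p$ through its action on the Lie algebra. We take logarithms in the relation $\sum_i\chi_i(A_\kappa P')_i=0$ and use~\eqref{eq.lipschitz}. This yields
\[ \Big|\lambda\kappa\sum_i\chi_iw_i\Big|\leq\exp(-N). \]
The~$\chi_i$ lie in~$\Q$ or in an imaginary quadratic field, and $K$ is totally real, so that $\sum\chi_iw_i\neq0$. Thus $\kappa\sum\chi_iw_i$ is a nonzero algebraic integer of degree at most~$2d$, whose complex absolute values are $O(N^{d+1})$. Its $p$-adic absolute value is therefore at least $N^{-O(1)}$, a contradiction.
\end{proof}

\begin{prop}\label{prop.tate}
Let $E=E_q$ be a Tate curve over~$\Q_p$ and let $d\geq6$. Let $\xi_1,\dots,\xi_d\in\C_p$ be multiplicatively independent algebraic numbers such that $\abs{\xi_j}=1$. Then
\[ \trdeg_\Q k_E\big(u_q(\xi_1),\dots,u_q(\xi_d)\big)\geq d/5. \]
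\end{prop}
\begin{proof}
Replacing the~$\xi_j$ by powers, we assume that $\abs{\xi_j-1}\leq1/p$. Put $P_j=u_q(\xi_j)$.

Let $\Theta(z)=(1-z)\prod_{m\geq1}(1-q^mz)(1-q^m/z)$. The functions $e_0=\Theta^3X_q$ and $e_1=\Theta^3Y_q$ are analytic on~$\C_p^\times$, and their Laurent coefficients lie in~$\Z_p$. If $\abs{z-1}<1$, then $\abs{e_1(z)}=1$, and $t(u_q(z))=e_0(z)/e_1(z)$ has absolute value $\abs{z-1}$.

Since $\Theta(qz)=-z^{-1}\Theta(z)$, the Laurent coefficients~$b_m$ of a product $e_0^je_1^{N-j}$ satisfy $b_{m+3N}=\pm q^mb_m$. Using this relation $\lfloor\abs m/6N\rfloor$ times, we obtain
\begin{equation}\label{eq.decay}
v_p(b_m)\geq m^2/24N\qquad\text{for }\abs m\geq6N.
\end{equation}

Let $N$ be large, and set
\[ H=N^2,\qquad M=N^{d+4},\qquad S=\lfloor3^{-d}N^{2d+6}\rfloor. \]
Let $R\in\Z[U_1,\dots,U_d,T_1,\dots,T_d]$ have degree at most~$M$ in each~$U_i$ and at most~$N$ in each~$T_i$. We associate with it the Laurent series
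\[ f_R(z_1,\dots,z_d)=\prod_ie_1(z_i)^N\cdot R\big(z_1,\dots,z_d,t(u_q(z_1)),\dots,t(u_q(z_d))\big). \]
By~\eqref{eq.decay}, its coefficients with indices outside $[-M,2M]^d$ are divisible by~$p^S$. Moreover,
\[ (M+1)^d(N+1)^dN^{d+6}>(3M+1)^dS. \]
The pigeonhole principle thus gives $R\neq0$, with coefficients bounded by $p^{N^{d+6}}$, such that all coefficients of~$f_R$ are divisible by~$p^S$.

For $A\in\mathrm M_d(\Z)$, let $\xi^A$ be the point with coordinates $\prod_j\xi_j^{A_{ij}}$; its image under~$u_q$ is~$AP$. Consider the families $\mathscr Q(R(\xi^A,\cdot),A)$ for all~$A$ with entries in $[0,2dH]$. We multiply their members by a positive integer of size $\exp(O(MH))$, so that their coefficients are integers of $\Q(\xi_1,\dots,\xi_d)$. The first two conditions of theorem~\ref{theo.criterion} then hold with
\[ \delta=5,\qquad\sigma=d+6,\qquad\mu=2d+6. \]
It remains to check the third one, with $\nu=d+3$.

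Let $\theta'$ be a common zero at distance at most $\exp(-N^{d+3})$ from~$\theta$. The $j$-invariant of~$E'$ is not integral, so that $\End E'=\Z$. We apply theorem~\ref{theo.zero} to $\Gm^d\times E'^d$ and to the set~$\Sigma$ of points $(\xi^A,AP')$, where $A$ has entries in $[0,H]$. We obtain a subgroup $T\times B$, with $(\tau,\beta)\neq(0,0)$, such that the number~$C$ of its cosets which meet~$\Sigma$ satisfies
\[ C\deg B\leq c_0M^\tau N^\beta. \]

The torus~$T$ is defined by an integer matrix~$\psi$ of rank~$\tau$. Since the~$\xi_j$ are multiplicatively independent, the coset of $(\xi^A,AP')$ determines~$\psi A$. Hence $C\geq H^{d\tau}\geq M^\tau$, and $\deg B\leq c_0N^d$.

Let $\chi$ be given by lemma~\ref{lemm.norm}. Assume that $A$ and~$A'$ give the same coset, and let $h$ be a row of $\chi(A-A')$. Its entries are $O(N^{d+2})$, and $\sum h_jP'_j=0$. By~\eqref{eq.lipschitz},
\[ \Big|\prod_j\xi_j^{h_j}-1\Big|=\Big|t\Big(\sum h_jP_j\Big)\Big|\leq\exp(-N^{d+3}). \]
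If $h\neq0$, Liouville's inequality bounds the left hand side from below by $\exp(-O(N^{d+2}))$. So $h=0$. The coset therefore determines~$\chi A$ as well, and $C\geq H^{d\beta}$.

With $m=\max(\tau,\beta)\geq1$, we have shown that $N^{2dm}\leq c_0N^{(d+5)m}$. Since $d\geq6$, this is absurd for large~$N$.
\end{proof}

\section{Wildly ramified cyclic extensions}\label{sec.wild}

\subsection{}\label{ss.local}
Let $L$ be a totally ramified cyclic extension of~$\Q_p$ of degree $d=p^r$, where $r\geq1$. Let $\OO$ be its ring of integers and $v$ its normalized valuation. Let $\gamma$ be a generator of its Galois group~$G$, and set
\[ \eps=\gamma-1,\qquad\phi=d-d/p. \]
Let $V\subset L$ be the kernel of the trace to the subfield of degree~$d/p$. By the normal basis theorem, the $G$-module~$V$ is isomorphic to $\Q_p(\zeta)$, where $\gamma$ acts by multiplication by a primitive $d$th root of unity~$\zeta$. In particular, $\eps^\phi$ acts on~$V$ as~$p\eta$, for some unit~$\eta$ of~$\Z_p[\zeta]$.

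\begin{prop}\label{prop.rank}
Assume that $p>400^n$. Let $y_1,\dots,y_n\in V$ be linearly independent over~$\Q_p$, and let $c_1,\dots,c_n\in L$ be not all zero. Then the numbers
\[ c_1g(y_1)+\dots+c_ng(y_n),\qquad g\in G, \]
span a $\Q_p$-vector space of dimension greater than $5d/6+8$.
\end{prop}

We shall exhibit, in this space, that many elements whose valuations are distinct modulo~$d$. This requires three lemmas.

\begin{lemm}\label{lemm.pi}
There is a uniformizer~$\pi$ of~$L$ such that $w=\gamma(\pi)/\pi$ satisfies $w\equiv1+\pi\pmod{\pi^2}$.
\end{lemm}
\begin{proof}
We use the ramification groups of \cite[IV and XV]{Se}. Since $G$ is a $p$-group, $G_1=G$. If $G_2=G$, then $G^2=G$. But $G^2$ is the image of $1+p^2\Z_p=(1+p\Z_p)^p$ under the reciprocity map, so that it consists of $p$th powers. Hence $\gamma\notin G_2$. For any uniformizer~$\pi_0$, we thus have $\gamma(\pi_0)/\pi_0\equiv1+b\pi_0\pmod{\pi_0^2}$ with $b\in\Z_p^\times$. Take $\pi=b\pi_0$.
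\end{proof}

\subsection{}
Let $\partial=\pi^{-1}\eps$, acting coordinatewise on~$L^n$. For $f\in L^\times$, one has $\gamma(f)/f\equiv1\pmod\pi$, so that $v(\partial f)\geq v(f)$. Since $\OO=\Z_p+\pi\OO$, it follows that $\partial\OO\subset\pi\OO$. Moreover,
\[ \partial(fZ)=\gamma(f)\,\partial Z+\partial(f)\,Z\qquad(f\in L,\ Z\in L^n). \]

We say that an $\OO$-submodule $\Lambda\subset L^n$ is \emph{stable} if $\partial\Lambda\subset\Lambda$. In that case $\pi\Lambda$ is stable too, and $\partial$ induces an $\F_p$-linear endomorphism~$\bar\partial$ of $\Lambda/\pi\Lambda$. A stable module is preserved by $\gamma=1+\pi\partial$, hence by~$\Z_p[G]$.

Let $Y=(y_1,\dots,y_n)$. For $m\geq0$, we set
\[ Z_m=\pi^{-m}\eps^mY,\qquad\Lambda_m=\sum_{j\geq m}\OO Z_j. \]
The product rule gives $\partial Z_m=w^{-m}Z_{m+1}+\pi^{-1}(w^{-m}-1)Z_m$, that is,
\begin{equation}\label{eq.rec}
Z_{m+1}=w^m\,\partial Z_m+\frac{w^m-1}\pi\,Z_m.
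\end{equation}
We write $(X)_h=X(X+1)\cdots(X+h-1)$.

\begin{lemm}\label{lemm.lattices}
The modules $\Lambda_0\supset\Lambda_1\supset\dots\supset\Lambda_\phi$ are stable lattices of rank~$n$, and $\Lambda_\phi=\pi^{d/p}\Lambda_0$.

Let $0\leq m\leq\phi$, and let $I$ be the characteristic polynomial of~$\bar\partial$ on $\Lambda_m/\pi\Lambda_m$. There is a linear isomorphism $\F_p[X]/(I)\to\Lambda_m/\pi\Lambda_m$ which maps $(X+m)_h$ to the class of~$Z_{m+h}$, for every $h\geq0$.
\end{lemm}
\begin{proof}
By~\eqref{eq.rec}, each~$\Lambda_m$ is stable. It is bounded, because $\eps$ increases valuations by at least~$1$.

For $Y'\in V^n$, let $\Lambda(Y')=\sum_{h\geq0}\OO\,\pi^{-h}\eps^hY'$. Formula~\eqref{eq.rec}, applied to~$Y'$, shows that this is the smallest stable module containing~$Y'$. In particular, $\Lambda_0=\Lambda(Y)$ contains all the vectors~$gY$. These span~$L^n$, because the~$y_i$ are linearly independent over~$\Q_p$. Since $\eta$ and~$\eta^{-1}$ come from~$\Z_p[G]$, we also have $\Lambda(\eta Y)=\Lambda(Y)$. Consequently,
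\[ \Lambda_\phi=\pi^{-\phi}\Lambda(\eps^\phi Y)=\pi^{-\phi}p\,\Lambda_0=\pi^{d/p}\Lambda_0. \]
This proves the first assertion.

By lemma~\ref{lemm.pi}, one has $w^j\equiv1$ and $(w^j-1)/\pi\equiv j$ modulo~$\pi$. In $\Lambda_m/\pi\Lambda_m$, formula~\eqref{eq.rec} thus reads $\bar Z_{j+1}=(\bar\partial+j)\bar Z_j$ for $j\geq m$. Hence $\bar Z_{m+h}=(\bar\partial+m)_h\bar Z_m$. The map $f\mapsto f(\bar\partial)\bar Z_m$ is then a surjection between two spaces of dimension~$n$.
\end{proof}

\begin{lemm}\label{lemm.det}
Let $I\in\F_p[X]$ be monic of degree~$n$, and let $0\leq h_1<\dots<h_n<p$. The number of $m\in\F_p$ such that $(X+m)_{h_1},\dots,(X+m)_{h_n}$ are linearly dependent modulo~$I$ is at most $h_1+\dots+h_n-\binom n2$.
\end{lemm}
\begin{proof}
Let $J$ be an indeterminate. The coefficient of~$X^i$ in $(X+J)_h$ is $\binom hiJ^{h-i}$, up to terms of lower degree in~$J$. For $i<n$, this remains true after reduction modulo~$I$, because the powers~$X^{i'}$ with $i'\geq n$ only contribute terms of degree at most $h-n$.

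Let $\Delta(J)$ be the determinant of the $n$ polynomials $(X+J)_{h_l}$ modulo~$I$, in the basis $1,X,\dots,X^{n-1}$. Its degree is at most $\sum h_l-\binom n2$, and its coefficient in this degree is
\[ \det\left(\binom{h_l}i\right)_{l,i}=\frac{\prod_{l<l'}(h_{l'}-h_l)}{0!\,1!\cdots(n-1)!}. \]
This is nonzero in~$\F_p$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of proposition~\ref{prop.rank}]
We view $c=(c_1,\dots,c_n)$ as a linear form on~$L^n$. For $0\leq m\leq\phi$, we define an integer~$e(m)$ by $c(\Lambda_m)=\pi^{e(m)}\OO$. The function~$e$ is nondecreasing, and $e(\phi)=e(0)+d/p$. Let us call an integer $m\in[0,\phi-1]$ \emph{good} if $v(c(Z_m))=e(m)$.

For good~$m$, the number $c(\eps^mY)$ has valuation $m+e(m)$. These valuations are strictly increasing and lie in $[e(0),e(0)+d-1]$. They are thus distinct modulo $v(\Q_p^\times)=d\Z$, and the corresponding numbers are linearly independent over~$\Q_p$. These numbers belong to the span of the~$c(gY)$. It therefore suffices to bound from below the number~$\rho$ of good integers.

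Let us call $m\in[0,\phi-6n]$ \emph{regular} if any $n$ of the $6n$ vectors $Z_m,\dots,Z_{m+6n-1}$ give a basis of $\Lambda_m/\pi\Lambda_m$. Assume that $m$ is regular. The form $\pi^{-e(m)}c$ induces a nonzero linear form on $\Lambda_m/\pi\Lambda_m$, which vanishes on at most $n-1$ of these vectors. If it does not vanish on~$Z_j$, then
\[ e(m)\leq e(j)\leq v(c(Z_j))=e(m), \]
so that $j$ is good. The interval $[m,m+6n-1]$ thus contains at least $5n+1$ good integers.

We now count regular integers. As $\{h_1,\dots,h_n\}$ runs over the $n$-element subsets of $\{0,\dots,6n-1\}$, the mean value of $\sum h_l-\binom n2$ is $5n^2/2$. Set
\[ D=\frac{5n^2}2\binom{6n}n. \]
On an interval of $R$ consecutive integers where $\Lambda_m$ is constant, the polynomial~$I$ is constant. By lemmas~\ref{lemm.lattices} and~\ref{lemm.det}, such an interval contains at most $D(R/p+1)$ integers which are not regular.

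The module $\Lambda_0/\Lambda_\phi$ has length $nd/p$, so that $[0,\phi-6n]$ splits into at most $1+nd/p$ such intervals. The total number of integers which are not regular is thus at most
\[ D\Big(\frac\phi p+1+\frac{nd}p\Big)\leq(n+2)D\,\frac dp. \]
Hence there are at least $d(1-C/p)$ regular integers, where $C=1+6n+(n+2)D$.

Each good integer belongs to at most $6n$ of the intervals $[m,m+6n-1]$. Therefore
\[ \rho\geq\frac{5n+1}{6n}\,d\Big(1-\frac Cp\Big)=\frac{5d}6+\frac d{6np}\big(p-(5n+1)C\big). \]
By induction on~$n$, one has $\binom{6n}n\leq\frac25\,15^n$, because the ratio of two consecutive terms is at most $6^6/5^5<15$. Thus $D\leq n^215^n$. Using $n^4\leq16^{n-1}$, we get
\[ (5n+1)C+48n\leq18n^415^n+90n^2\leq24n^415^n\leq\tfrac32\,240^n\leq400^n<p. \]
Since $d\geq p$, it follows that $\rho>5d/6+8$.
\end{proof}

\begin{rema}
Some condition relating $n$ and~$p$ is necessary in proposition~\ref{prop.rank}. If $d=p$ and $n=p-1$, every family $(b_g)\in L^G$ with sum zero has the form $(\sum c_ig(y_i))_g$, and it may span a space of dimension one.
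\end{rema}

\section{Galois modules of points}\label{sec.modules}

\subsection{}
We keep the notation of~\S\ref{ss.local}. Let $E$ be an elliptic curve over~$\Q_p$ and let $k$ be a field such that $k_E\subset k\subset\Q_p$.

For a finite-dimensional subspace~$\N$ of $E(L)\otimes\Q$, let $k(\N)\subset L$ be the field generated over~$k$ by the coordinates of all points of~$E(L)$ whose classes lie in~$\N$. Its transcendence degree over~$k$ is at most $\dim\N$, and it is stable under~$G$ if $\N$ is. We say that points $P_1,\dots,P_n$ are \emph{algebraically independent} over a field $F\supset k$ if $\trdeg_FF(P_1,\dots,P_n)=n$.

Let $\M\subset E(L)\otimes\Q$ be a cyclic $\Q[G]$-module. It decomposes as $\M=\M'\oplus\M^{\mathrm{new}}$, where $\M'$ consists of the invariants of the subgroup of order~$p$ of~$G$. One has $\dim\M'\leq d/p$, and $\M^{\mathrm{new}}$ is either zero or isomorphic to~$\Q(\zeta)$.

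\begin{prop}\label{prop.dichotomy}
Assume that $p>400^n$. Let $P_1,\dots,P_n\in E(L)$ be points whose classes belong to~$\M$ and are linearly independent modulo~$\M'$. Then one of the following assertions holds:
\begin{enumerate}
\item the points $P_1,\dots,P_n$ are algebraically independent over $k(\M')$;
\item one has $\trdeg_kk(\M)<d/6-8$.
\end{enumerate}
\end{prop}
\begin{proof}
After multiplying the~$P_i$ by an integer and subtracting points with classes in~$\M'$, we may assume that their classes lie in~$\M^{\mathrm{new}}$.

Set $F=k(\M)$ and $F'=k(\M')$. The $F$-vector space $\Omega=\Omega_{F/F'}$ of K\"ahler differentials has dimension $\trdeg_{F'}F$. Since $G$ preserves both fields, it acts semilinearly on~$\Omega$.

The map $P\mapsto P^*\omega$ from $E(F)$ to~$\Omega$ is additive, because $\omega$ is invariant. It is $G$-equivariant, because $\omega$ is defined over~$k$. It thus induces an equivariant $\Q$-linear map $\varpi\colon\M^{\mathrm{new}}\to\Omega$. As $\omega$ generates the sheaf of differentials of~$E$, the transcendence degree over~$F'$ of a family of points is the rank over~$F$ of the corresponding forms~$P^*\omega$. In particular, $\varpi$ induces a surjective $L$-linear map
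\[ L\otimes_\Q\M^{\mathrm{new}}\to L\otimes_F\Omega. \]
Let $W$ be its kernel; then $\trdeg_{F'}F=\phi-\dim_LW$.

Assume that (1) fails. There is then a relation $\sum c_i\varpi(P_i)=0$, where the $c_i\in F$ are not all zero. Applying~$G$ to it, we see that $W$ contains the vectors
\[ W_g=\sum_ig(c_i)\otimes gP_i,\qquad g\in G. \]

Choose an isomorphism of $\Q_p[G]$-modules $\Q_p\otimes\M^{\mathrm{new}}\simeq V$, and let $y_i\in V$ be the image of~$P_i$. The~$y_i$ are linearly independent over~$\Q_p$. The $L$-linear map
\[ L\otimes_{\Q_p}V\to L^G,\qquad c\otimes y\mapsto(c\cdot h(y))_{h\in G}, \]
is injective. Since $G$ is commutative, it maps~$W_g$ to $(g(b_h))_h$, where $b_h=\sum_ic_ih(y_i)$.

By Galois descent, the rank of the matrix $(g(b_h))_{g,h}$ is the dimension of the $\Q_p$-vector space spanned by the~$b_h$. Proposition~\ref{prop.rank} shows that $\dim_LW>5d/6+8$. Consequently,
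\[ \trdeg_kF\leq\frac dp+\phi-\dim_LW<\frac d6-8.\qedhere \]
\end{proof}

\section{Proof of theorem~\ref{mt}}\label{sec.proof}

\subsection{}
Choose $r$ such that $L_r$ contains the~$\alpha_i$ in case~(1), and contains~$\xi$ in case~(2). We define a subspace $\M\subset E(L_r)\otimes\Q$ and points $P_1,\dots,P_n$ as follows.

In case~(1), $\M$ is the image of the injective equivariant map
\[ K_r\to E(L_r)\otimes\Q,\qquad\alpha\mapsto\exp_E(p^m\lambda\alpha)\otimes p^{-m}\quad(m\text{ large}), \]
and $P_i=\exp_E(\lambda\alpha_i)$.

In case~(2), let $\Gamma$ be the group generated by the conjugates of~$\xi$ over~$\Q_p$. We set $\M=u_q(\Gamma)\otimes\Q$ and $P_i=u_q(\xi_i)$.

In both cases, $\M$ is a cyclic module over the rational group ring of $\Gal(L_r/\Q_p)$; in case~(1), this is the normal basis theorem. For $0\leq j\leq r$, let $\M_j$ be the space of invariants of $\Gal(L_r/L_j)$ in~$\M$. It is a direct summand of~$\M$, hence is cyclic, and it is contained in $E(L_j)\otimes\Q$. Relatively to the field~$L_j$, for $j\geq1$, one has $(\M_j)'=\M_{j-1}$.

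The hypotheses of the theorem imply that the classes of the~$P_i$ are linearly independent modulo~$\M_0$. In case~(2), this uses the fact that the kernel~$q^\Z$ of~$u_q$ is contained in~$\Q_p^\times$.

\begin{lemm}\label{lemm.lower}
If $j\geq1$ and $\M_j\neq\M_{j-1}$, then $\trdeg_\Q k(\M_j)\geq(p^j-3)/6$.
\end{lemm}
\begin{proof}
In case~(1), apply proposition~\ref{prop.exp} to~$K_j$, after multiplying~$\lambda$ by a power of~$p$.

In case~(2), let $\gamma$ generate $\Gal(L_j/\Q_p)$. The space $\M_j^{\mathrm{new}}$ has dimension $\phi=p^j-p^{j-1}$, and $\gamma-1$ is invertible on it. It thus has a basis consisting of points $u_q(\gamma(z)/z)$, with $z\in\Gamma\cap L_j$. The $\phi$ numbers $\gamma(z)/z$ are algebraic, multiplicatively independent, and of absolute value~$1$. Proposition~\ref{prop.tate} gives the lower bound $\phi/5\geq p^j/6$.
\end{proof}

\subsection{}
Let $\N\subset\M$ be the span of the~$P_i$. Since $\N\cap\M_0=0$, it has a basis $\mathscr B_1\cup\dots\cup\mathscr B_r$, where $\mathscr B_j$ consists of points of~$E(L_j)$ whose classes lie in~$\M_j$ and are linearly independent modulo~$\M_{j-1}$.

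For every~$j$ such that $\mathscr B_j$ is not empty, we apply proposition~\ref{prop.dichotomy} to $L_j$, $\M_j$ and~$\mathscr B_j$, a set of at most $n$ points. Its second alternative would give
\[ \trdeg_\Q k(\M_j)<7+\frac{p^j}6-8<\frac{p^j-3}6, \]
which contradicts lemma~\ref{lemm.lower}. The points of~$\mathscr B_j$ are therefore algebraically independent over $k(\M_{j-1})$, a field over which the points of $\mathscr B_1,\dots,\mathscr B_{j-1}$ are defined.

Adding up transcendence degrees, we get $\trdeg_kk(\N)=n$. The field $k(\N)$ is algebraic over the field generated over~$k$ by $x(P_1),\dots,x(P_n)$. These $n$ numbers are thus algebraically independent over~$k$, and theorem~\ref{mt} is proved.\qed

\section{Consecutive conjugates}

For tuples of consecutive Galois conjugates, a simple recurrence can replace proposition~\ref{prop.rank}. This gives algebraically independent families of any length, for every odd prime~$p$.

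\begin{theo}
Let $n\geq1$ and let $\ell\geq6n+40$ be a prime number. Let $L/\Q_p$ be a cyclic extension of degree~$\ell$, let $\gamma$ generate its Galois group, and let $E$ be an elliptic curve over~$\Q_p$. Assume that $P\in E(L)$ has one of the following forms:
\begin{enumerate}
\item $P=\exp_E(\lambda\alpha)$, where $\lambda\in\Q_p^\times$, $\abs{\lambda\alpha}\leq1/p$, and $K=\Q(\alpha)$ is a cyclic number field of degree~$\ell$ such that $L=\Q_pK$;
\item $E=E_q$ and $P=u_q(\xi)$, where $\xi\in L^\times$ is algebraic over~$\Q$ and has infinite order modulo~$\Q_p^\times$.
\end{enumerate}
Then $P,\gamma P,\dots,\gamma^{n-1}P$ are algebraically independent over~$k_E$.
\end{theo}
\begin{proof}
Otherwise, there is an integer $m<n$ such that $\gamma^mP$ is algebraic over the field $F=k_E(P,\dots,\gamma^{m-1}P)$. Applying~$\gamma$ repeatedly, we see that all conjugates of~$P$ are algebraic over~$F$. One has $\trdeg_\Q F\leq n+4$.

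The only nontrivial irreducible rational representation of a group of order~$\ell$ has dimension $\ell-1$. In case~(1), it follows that $K$ is spanned by~$1$ and the conjugates of~$\alpha$, and proposition~\ref{prop.exp} gives $(\ell-3)/6\leq n+5$. In case~(2), it follows that the numbers $\gamma^{i+1}(\xi)/\gamma^i(\xi)$, for $0\leq i\leq\ell-2$, are multiplicatively independent, and proposition~\ref{prop.tate} gives $(\ell-1)/5\leq n+4$. Both inequalities contradict the assumption on~$\ell$.
\end{proof}

\end{document}
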